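\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amssymb,mathtools,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

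\title[Ricci solitons with broken asymptotic symmetries]{On four-dimensional Ricci solitons with broken asymptotic symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every large $n$, we construct a smooth complete steady gradient Ricci soliton in dimension four which has finite isometry group and is asymptotic to the cylinder over $SU(2)/\tilde D_n$, where $\tilde D_n$ is the binary dihedral group. This link is homogeneous. The examples therefore disprove the folklore conjecture that a homogeneous link forces cohomogeneity one, and show that the kernel hypothesis in Law's classification cannot be removed.

The same construction gives asymptotically conical shrinking gradient Ricci solitons on infinitely many four-manifolds, none of them K\"ahler. In both cases we resolve an orbifold point by a space which is almost Ricci-flat: a Gibbons--Hawking space with a ring of centers, into which a small gravitational instanton is inserted with the opposite orientation.
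\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{gradient Ricci soliton} (GRS) is a complete Riemannian manifold $(M,g)$ with a function $f$ such that
\begin{equation} \label{eq:GRS}
\Ric = \nabla^2 f + \lambda g
\end{equation}
for a constant $\lambda$. We are concerned with \emph{steady} ($\lambda=0$) and \emph{shrinking} ($\lambda>0$) solitons in dimension four, which are the basic models for singularities of four-dimensional Ricci flow.

Let $\Gamma\subset SO(4)$ be a finite group acting freely on $\Sph^3$. A steady GRS is \emph{asymptotically $\Sph^3/\Gamma$-cylindrical} if its Ricci flow, rescaled by the scalar curvature along any divergent sequence of points, converges to the shrinking round cylinder $(\Sph^3/\Gamma)\times\R$. By the work of Bamler--Chow--Deng--Ma--Zhang \cite{BCDMZ}, this is one of the few possible behaviors at infinity of a steady singularity model. The central question about such solitons is whether the symmetries of the link $\Sph^3/\Gamma$ extend to the interior.

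For $\Gamma=\{1\}$ they do, and the soliton is Bryant's \cite{Bryant}. Brendle \cite{Brendle13,Brendle14} proved this assuming positive sectional curvature, and Chan--Lai \cite{ChanLai} recently removed that assumption. For other groups there are the cohomogeneity one solitons of Appleton \cite{Appleton} and their quotients. These results support the following folklore conjecture, recorded by Deng--Wang \cite{DengWang}, who classified the noncollapsed cohomogeneity one examples.

\begin{conjecture} \label{conj}
A four-dimensional steady GRS whose tangent flow at infinity is $(\Sph^3/\Gamma)\times\R$, with $\Sph^3/\Gamma$ homogeneous, has cohomogeneity one.
\end{conjecture}

Law \cite{Law} related this question to the stability operator
\[
Lh=\Delta h+\nabla_{\nabla f}h+2\Rm(h)
\]
on symmetric $2$-tensors. He showed that the number of independent Killing fields lost between the link and the soliton is at most $\dim\ker_{L^2(e^f)}L$. He deduced that an asymptotically $SU(2)/\Gamma$-cylindrical steady GRS with trivial kernel is a finite quotient of a Bryant or Appleton soliton \cite[Theorems 1.4 and 1.8]{Law}. In this paper we show that, without a hypothesis on the kernel, every Killing field can be lost.

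\subsection{Steady solitons without continuous symmetry}

Let $(\R^4,g_B,f_B)$ be the Bryant soliton, normalized by $R+|\nabla f_B|^2=1$ and $f_B(0)=0$. Let $\tilde D_n\subset SU(2)$ be the binary dihedral group of order $4n$, acting on $\R^4=\mathbb H$ by right multiplication.

\begin{theorem} \label{thm:steady}
For every sufficiently large $n$, there is a steady GRS $(M,g,f)$ on a smooth four-manifold with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The complement of a compact set is identified with the end of $\R^4/\tilde D_n$, and there
\[
|\nabla^j(g-g_B)|+|\nabla^j(f-f_B)|\le C_{j,n}\,e^{-2f_B/3}\qquad\text{for all } j\ge0.
\]
In particular, $(M,g,f)$ is noncollapsed and asymptotically $SU(2)/\tilde D_n$-cylindrical.
\item The isometry group of $(M,g)$ is finite.
\item The Euler characteristic of $M$ is $n-1$.
\end{enumerate}
\end{theorem}

Since $SU(2)$ acts transitively on the link, the next statement follows from Theorem \ref{thm:steady} and \cite[Theorem 1.4]{Law}.

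\begin{corollary}
Conjecture \ref{conj} is false. The solitons of Theorem \ref{thm:steady} have $\dim\ker_{L^2(e^f)}L\ge3$, and the kernel hypothesis cannot be dropped from the classification in \cite[Theorem 1.8]{Law}.
\end{corollary}

The free $\Z_2$-quotient of Appleton's soliton on $\O_{\mathbb{CP}^1}(-2n)$ has the same link and has Euler characteristic $1$. So the asymptotic cylinder of a smooth four-dimensional steady GRS does not even determine its topology.

\subsection{Non-K\"ahler shrinking solitons}

To our knowledge, every previously known smooth four-dimensional shrinking GRS is Einstein, locally K\"ahler, or a quotient of $\Sph^3\times\R$. The only known nonflat asymptotically conical example is the K\"ahler soliton of Feldman--Ilmanen--Knopf \cite{FIK}. In higher dimensions, non-K\"ahler examples were found by Angenent--Knopf \cite{AK} (asymptotically conical, in dimensions five to nine) and by Buttsworth--Wood \cite{BW} (compact, in dimension eight). Changing one building block in the proof of Theorem \ref{thm:steady} gives examples in dimension four.

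\begin{theorem} \label{thm:shrinker}
For every sufficiently large $n$, there is an asymptotically conical shrinking GRS on a smooth four-manifold with Euler characteristic $n+2$ and with one end, diffeomorphic to $(0,\infty)\times\Sph^3/\Z_n$. It is not K\"ahler for any complex structure.
\end{theorem}

Stolarski \cite{Stolarski} proved that every asymptotically conical shrinking GRS models a finite-time singularity of some Ricci flow on a closed manifold. This gives the following consequence.

\begin{corollary}
Ricci flows on closed four-manifolds have non-K\"ahler asymptotically conical singularity models of infinitely many topological types.
\end{corollary}

\begin{remark}
We do not obtain an explicit lower bound for $n$. The construction does not produce steady solitons with cyclic links, so the uniqueness question for Appleton's solitons raised in \cite{ChanLai} remains open. It also does not produce compact shrinkers.
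\end{remark}

\subsection{The construction}

We resolve the orbifold point of a quotient of the Bryant or Gaussian soliton. Gluing in a Ricci-flat ALE space is obstructed, as Biquard \cite{Biquard} found for Einstein metrics; see Deruelle--Ozuch \cite{DO} for solitons. A small bubble tends to shrink in the Bryant soliton, and to grow relative to the Gaussian shrinker. We cancel this tendency by using a bubble which is not quite Ricci-flat.

Take a Gibbons--Hawking space whose $k$ centers form a regular polygon. For large $k$, its circle fibers have length of order $1/k$. Over the midpoint of the polygon we insert an ALF gravitational instanton \emph{with the opposite orientation}. Its mass parameter is $m=1$ for Taub--NUT space and $m=-4$ for the Atiyah--Hitchin manifold. Now glue the result at scale $\epsilon$ into a soliton with constant $\Lambda$ in \eqref{eq:GRS} and sectional curvature $K$ at the orbifold point. The symmetries of the polygon leave a single obstruction, whose leading term is proportional to
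\[
\frac{2m}{k}-(\Lambda-2K)\epsilon^2 .
\]
It can vanish for the Bryant soliton if $m<0$, and for the Gaussian shrinker if $m>0$.

Inserting the Atiyah--Hitchin manifold into a Gibbons--Hawking space with the \emph{same} orientation is an idea of Sen \cite{Sen}, carried out by Foscolo \cite{Foscolo} and Schroers--Singer \cite{SS}. Brendle--Kapouleas \cite{BK} studied the interaction of oppositely oriented Eguchi--Hanson metrics. The tensor with which we detect the obstruction is the one used by Biquard--Hein \cite{BH}.

\subsection*{Structure of the paper}

In \S\ref{sec:blocks}, we describe the building blocks and prove Liouville theorems on them.

In \S\ref{sec:approx}, we construct approximate solitons.

In \S\ref{sec:linear}, we prove a linear estimate with controlled dependence on $k$, and solve the soliton equation up to one real obstruction.

In \S\ref{sec:balance}, we compute the obstruction and show that it vanishes for some $\epsilon$.

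In \S\ref{sec:proofs}, we prove Theorems \ref{thm:steady} and \ref{thm:shrinker}.

\section{Geometry of the building blocks} \label{sec:blocks}

We identify vector fields with $1$-forms and write $\beta_g(h)=\div h-\frac12\nabla\tr h$. With $\Delta_L$ the Lichnerowicz Laplacian, we have the standard identities
\begin{equation} \label{eq:bianchi}
\beta_g(\Ric_g)=0,\qquad \beta_g(\L_Zg)=\Delta Z+\Ric(Z),\qquad \Ric_g'(h)=-\tfrac12\Delta_Lh+\tfrac12\L_{\beta_g(h)}g .
\end{equation}
On a Ricci-flat manifold, $L$ means $\Delta+2\Rm=\Delta_L$. On $\R^3$ we write $s=|x|$, and $\nabla_0,\Delta_0,*$ are the Euclidean operators. Throughout, $\eta=1/100$.

\subsection{Gibbons--Hawking metrics}

Let $W>0$ be harmonic on an open subset of $\R^3$. Let $\theta$ be a connection with $d\theta=*dW$ on a principal bundle with fiber $\R/2\pi\delta\Z$. The Gibbons--Hawking metric \cite{GH}
\[
W|dx|^2+W^{-1}\theta^2
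\]
is hyperk\"ahler, with self-dual K\"ahler forms $\omega_a=\theta\wedge dx_a-W{*dx_a}$. It extends smoothly by one point, called a \emph{nut}, over each pole of $W$ of the form $\delta/(2|x-p|)$. Its Laplacian on functions of $x$ is $W^{-1}\Delta_0$. The circle-invariant anti-self-dual forms are $\phi=\theta\wedge v+W{*v}$, where $v$ is a $1$-form on the base, and
\begin{equation} \label{eq:closed}
d\phi=0\quad\Longleftrightarrow\quad dv=0\ \text{ and }\ \div_0(W^2v)=0 .
\end{equation}

On any hyperk\"ahler four-manifold, a symmetric $2$-tensor can be written as $h=\frac14(\tr h)g+\sum_a\omega_a\circ\phi_a$ with anti-self-dual forms $\phi_a$. The operator $L$ acts as $\Delta$ on $\tr h$ and as minus the Hodge Laplacian on each $\phi_a$. Hence there is a universal $c>0$ such that, for compactly supported $h$,
\begin{equation} \label{eq:energy}
-\int\inner{Lh}{h}\ \ge\ c\int\Big(|d\tr h|^2+\sum_a|d\phi_a|^2\Big).
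\end{equation}

\subsection{Two ALF spaces} \label{subsec:ALF}

For $m\in\{1,-4\}$, consider the Gibbons--Hawking metric with $\delta=1$ and potential $1+m/(2s)$, for large $s$. We call it the \emph{model end}.

For $m=1$, it extends to the Taub--NUT space $Y_1$.

For $m=-4$, its cross-section is $SU(2)/\Z_4$, on which $SO(3)$ acts from the left. Right multiplication by the quaternion $\mathbf j$ gives an involution $\tau$ which commutes with $SO(3)$, covers $x\mapsto-x$, and reverses the connection. The Atiyah--Hitchin manifold $Y_{-4}$ is a complete hyperk\"ahler manifold with an isometric $SO(3)$-action, and it retracts onto $\RP^2$. Its end is equivariantly identified with the quotient of the model end by $\tau$, and the two metrics differ by $\O(e^{-cs})$ with all derivatives \cite{AH,GM}; see also \cite[\S3]{Foscolo}.

The space of $L^2$ harmonic $2$-forms has dimension one on $Y_1$ and is zero on $Y_{-4}$ \cite{Hitchin,HHM}.

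\begin{lemma} \label{lem:ALF}
Suppose $Lh=0$ on $Y_m$ and $|h|=\O(s^{-\eta})$. If $m=-4$, then $h=0$. If $m=1$, then $h=\nabla^2\inner{c}{x}$ for some $c\in\R^3$.
\end{lemma}

\begin{proof}
The trace of $h$ vanishes by the maximum principle. Let $\phi$ be one of the forms $\phi_a$. Then $\Delta|\phi|\ge-Cs^{-3}|\phi|$ on the end, and for $0<\gamma<1$ the function $s^{-\gamma}$ is a supersolution for large $s$. Comparing with $Cs^{-3/4}+ts^{-\eta/2}$ and letting $t\to0$ gives $|\phi|=\O(s^{-3/4})$. Elliptic estimates on local covers give $|\nabla^j\phi|=\O(s^{-3/4-j})$. This decay allows integration by parts, so $d\phi=0$.

On the model end, write $\phi$ in the frame $\theta\wedge dx_a+W{*dx_a}$, and let $v$ be the fiber average of its components. The fibers have bounded length, so the components differ from $v$ by $\O(s^{-7/4})$. The connection coefficients of the frame are $\O(s^{-2})$, so averaging the equation gives $\Delta_0v=\O(s^{-15/4})$. Thus $v=v_0/s+\O(s^{-7/4})$ for a constant $v_0$, with the corresponding derivative estimate. Averaging $d\phi=0$ gives $dv=\O(e^{-cs})$, which forces $v_0=0$. Therefore $\phi\in L^2$.

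The space of solutions $h$ thus has dimension zero if $m=-4$, and at most three if $m=1$. On $Y_1$ the functions $x_a$ are harmonic, and their Hessians are three independent solutions of size $\O(s^{-2})$.
\end{proof}

\subsection{The outer solitons} \label{subsec:outer}

We treat two cases together. In each, $(\R^4,g_o,f_o)$ is a rotationally symmetric solution of $\Ric=\nabla^2f_o+\Lambda g_o$, with sectional curvature $K$ at the origin, and $c_*=2m/(\Lambda-2K)$.
\[
\begin{array}{c|c|c|c|c|c}
\text{Case} & (g_o,f_o) & \Lambda & K & m & c_* \\ \hline
\text{steady} & (g_B,f_B) & 0 & 1/12 & -4 & 48 \\
\text{shrinking} & (|dz|^2,\,-|z|^2/4) & 1/2 & 0 & 1 & 4
\end{array}
\]
In global normal coordinates $z$, we have near the origin
\begin{equation} \label{eq:taylor}
\begin{gathered}
g_o=|dz|^2+H(z)+\O(|z|^4),\qquad H_{ij}(z)=-\tfrac K3\big(|z|^2\delta_{ij}-z_iz_j\big),\\
\nabla f_o=(3K-\Lambda)z+\O(|z|^3).
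\end{gathered}
\end{equation}

We record barriers for $\mathcal D=\Delta+\nabla_{\nabla f_o}+2|{\Rm}|$, valid for large $|z|$:
\begin{equation} \label{eq:barriers}
\begin{aligned}
&\text{steady:} && b=e^{-2f_o/3}, && \mathcal Db\le-b/9, && \mathcal D(e^{-f_o/2})\le0;\\
&\text{shrinking:} && b=1-|z|^{-2}, && \mathcal Db=-|z|^{-2}, && \mathcal D(\log|z|)\le0.
\end{aligned}
\end{equation}
In each case the last supersolution is much larger than $b$ at infinity. So the maximum principle on the end applies to tensors of size $\O(b)$.

On the Gaussian soliton, $g_o$ is a bounded solution of $Lh=0$. We remove it by modifying the gauge. Let $\sigma(h)$ be the Euclidean mean of $\sum_ih_{ii}$ over $\{1<|z|<2\}$. In the shrinking case, let $\Xi=\zeta_0(|z|)z$, where $\zeta_0\ge0$ is a nonzero bump function supported in $(1,2)$. In the steady case, let $\Xi=0$.

\begin{lemma} \label{lem:outer}
Suppose $Lh+\sigma(h)\L_\Xi g_o=0$ on $\R^4\setminus\{0\}$, with $|h|=\O(|z|^{-3/2})$ at the origin and $|h|=\O(b)$ at infinity. In the shrinking case, suppose also that $h$ is invariant under a subgroup of $O(4)$ acting irreducibly on $\R^4$. Then $h=0$.
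\end{lemma}

\begin{proof}
The singularity is removable because $|h|=o(|z|^{-2})$. In the steady case, $h\in L^2(e^{f_o})$. The Bryant soliton is strictly linearly stable \cite[Proposition 6.6]{Deruelle}, so $L$ has no kernel in this space.

In the shrinking case, take the trace and integrate against $e^{f_o}$. Since $\int(\div\Xi)e^{f_o}=\frac12\int\inner{\Xi}{z}e^{f_o}>0$, we get $\sigma(h)=0$. The components of $h$ are then bounded and harmonic for the Gaussian drift Laplacian, hence constant. By irreducibility $h$ is a multiple of $g_o$, and $\sigma(h)=0$ gives $h=0$.
\end{proof}

\section{Approximate solitons} \label{sec:approx}

Let $k$ be a large integer, even in the steady case, and let
\[
\delta=1/k,\qquad \epsilon^2\in[\tfrac12c_*\delta,\ 2c_*\delta],\qquad \lambda=\Lambda\epsilon^2 .
\]
Until \S\ref{sec:proofs}, constants are independent of $k$ and $\epsilon$, and $o(1)$ refers to $k\to\infty$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to such constants.

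\subsection{The ring} \label{subsec:ring}

Let $\mathcal C$ be the unit circle in the $x_1x_2$-plane, and let $p_j=(\cos2\pi j\delta,\sin2\pi j\delta,0)$ for $0\le j<k$. Define
\[
V=\frac\delta2\sum_j\frac1{|x-p_j|},\qquad W=V-\frac{m\delta}{2s}.
\]
The periods of $*dW$ lie in $2\pi\delta\Z$. So over the simply connected set $\R^3\setminus\{0,p_0,\dots,p_{k-1}\}$ there is a principal $\R/2\pi\delta\Z$-bundle with a connection $\theta$ satisfying $d\theta=*dW$, unique up to isomorphism. Let $P$ be its total space together with the $k$ nuts. The metric
\[
g_b=W|dx|^2+W^{-1}\theta^2
\]
is hyperk\"ahler on the part of $P$ where $s\ge\delta^{2/3}$. We integrate against the normalized measure $d\mathrm v=(2\pi\delta)^{-1}d\mathrm{vol}_{g_b}$, whose pushforward to $\R^3$ is $W\,dx$.

As $k\to\infty$, $W$ converges smoothly on compact subsets of $\R^3\setminus(\mathcal C\cup\{0\})$ to
\[
V_\infty(x)=\frac1{4\pi}\int_{\mathcal C}\frac{dp}{|x-p|}.
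\]
We now describe the three remaining regions.

\subsubsection*{Near the ring}
Let $T=\{\dist(x,\mathcal C)\le1/4\}$ and $d(x)=\min_j|x-p_j|$. Comparing sums with integrals gives, on $T$,
\begin{equation} \label{eq:W}
W\asymp\frac\delta d+\log\frac2{d+\delta},\qquad |\nabla_0^iW|\lesssim d^{-i}\Big(1+\frac\delta d\Big)\quad(i\ge1).
\end{equation}
Let $\ell\asymp\log k$ be the value at $p_0$ of $W-\delta/(2|x-p_0|)$. The $i$-th derivatives of this function are $\O(\delta^{-i})$ for $i\ge1$ and $|x-p_0|\le\delta$. Put
\begin{equation} \label{eq:nut}
x=p_0+\frac\delta\ell x',\qquad \rho_0=\frac\delta{\sqrt\ell}.
\end{equation}
Then $W/\ell\to1+1/(2|x'|)$, and $\rho_0^{-2}g_b$ converges smoothly to $Y_1$.

\subsubsection*{Near the origin}
By symmetry, $V=\frac12+\O(s^2)$. Write $\theta=\theta_0+\alpha$, where $\alpha=\O(s^2)$ is the primitive of $*dV$ obtained by radial integration from the origin. Set $U_0=\frac12+\frac{m\delta}{2s}$. Then $d(-\theta_0)=*dU_0$, and the substitution $x=2\delta x'$ shows that
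\begin{equation} \label{eq:model}
U_0|dx|^2+U_0^{-1}\theta_0^2
\end{equation}
is $2\delta^2$ times the model end of $Y_m$, with the circle action reversed.

Let $D_k\subset SO(3)$ be the rotation group of the polygon, of order $2k$. In the shrinking case, let $G$ be the group of all lifts of $D_k$ to $P$ that preserve $\theta$. In the steady case, let $G\cong D_k$ act through the $SO(3)$-action on the model end. The form $\alpha$ is $D_k$-invariant, and it is odd under $x\mapsto-x$ when $k$ is even. So in the steady case $G$ preserves $\theta$ and $\tau$ reverses it. Both extend uniquely to $P$ with these properties, and they still commute.

\subsubsection*{Near infinity}
Let $Q=1-m\delta$. Then $W=Q/(2s)+\O(s^{-3})$. Radial integration from infinity gives $\theta=\theta_\infty+\O(s^{-3})$, where $d\theta_\infty=*d(Q/2s)$. The Gibbons--Hawking metric $g_e$ of $(Q/(2s),\theta_\infty)$ is the flat metric on $\R^4/\Z_{k-m}$. Let $y$ be its Euclidean coordinates and $r=|y|$, so that $r^2=2Qs$. Then
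\begin{equation} \label{eq:ALE}
|\nabla^i(g_b-g_e)|\lesssim r^{-4-i}\qquad (r\ge5).
\end{equation}
In these coordinates $G$ acts linearly, and $\tau$ is right multiplication by $\mathbf j$. Put
\[
\Gamma=\tilde D_{(k+4)/2}\ \text{ (steady case)},\qquad \Gamma=\Z_{k-1}\ \text{ (shrinking case)}.
\]

\subsection{Gluing}

Let $M$ be obtained from $P\cap\{s\ge\delta^{2/3}\}$, divided by the free involution $\tau$ in the steady case, by attaching the compact part of $Y_m$ using \eqref{eq:model}. Then $M$ is a smooth manifold with a $G$-action, and its end is that of $\R^4/\Gamma$. We lift tensors to $P$ or to $\R^4$ when convenient.

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $g_Y$ be $2\delta^2$ times the metric of $Y_m$, and let
\[
U=W+\chi(4s)\frac{m\delta}s,\qquad g_1=U|dx|^2+U^{-1}\theta^2 .
\]
Thus $g_1=g_b$ for $s\ge1/2$, while $U=U_0+\O(s^2)$ for $s\le1/4$. On the end put $z=\epsilon y$. Let $g_\epsilon=\epsilon^{-2}g_o$, and let $X_\epsilon$ be the $g_\epsilon$-gradient of $f_o$. Define
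\[
g_0=\begin{cases}
g_Y & \text{on the attached part of } Y_m,\\
g_1+\chi(\delta^{-2/3}s)(g_Y-g_1) & \text{for } s\ge\delta^{2/3},\ r\le10,\\
g_e+\chi(2\epsilon r)(g_b-g_e)+(1-\chi(r/10))(g_\epsilon-g_e) & \text{for } r\ge10,
\end{cases}
\]
and $X_0=(1-\chi(r/10))X_\epsilon$. Both are $G$-invariant.

For a small symmetric $2$-tensor $h$, set
\begin{equation} \label{eq:E}
g=g_0+h,\qquad Z=X_0+\beta_{g_0}(h)+\epsilon^2\sigma(h)\Xi,\qquad E(h)=\Ric_g-\tfrac12\L_Zg-\lambda g .
\end{equation}
Here $\beta_{g_0}(h)$ is made into a vector field using $g_0$, and $\sigma(h)$ is computed from the components of $h$ in the coordinates $y$. We wish to solve $E(h)=0$. By \eqref{eq:bianchi},
\[
E(h)=E(0)-\tfrac12\mathbb Lh+\mathcal Q(h),\qquad
\mathbb Lh=\Delta_Lh+\L_{X_0}h+2\lambda h+\epsilon^2\sigma(h)\L_\Xi g_0,
\]
where $\mathcal Q(h)=\Ric_g-\Ric_{g_0}-\Ric'_{g_0}(h)-\frac12\L_{Z-X_0}h$ is at least quadratic in $h$. For $|z|\ge1$, the soliton equation shows that $\mathbb L$ is a rescaling of the operator in Lemma \ref{lem:outer}.

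\subsection{Weighted norms}

Define a local length scale by
\[
\rho=\begin{cases}
s+\delta & \text{for } s\le1/2,\\
\big(Wd\,(d+\delta/\ell)\big)^{1/2} & \text{on } T,\\
\max\{1,r\} & \text{elsewhere in } \{r\le1/\epsilon\},
\end{cases}
\]
with $\rho=\delta$ on the core of $Y_{-4}$, where $s$ is undefined. Let $w=\min\{\rho^{-\eta},\rho^{-3/2}\}$ in these regions. For $r\ge1/\epsilon$, set
\[
\rho=\epsilon^{-1},\quad w=\epsilon^{3/2}e^{-2f_o/3}\quad\text{(steady)},\qquad\qquad \rho=r,\quad w=\epsilon^{3/2}\quad\text{(shrinking)}.
\]
By \S\ref{subsec:ring}, we have $|\nabla^i\Rm_{g_0}|\lesssim\rho^{-2-i}$, and $\rho$ and $w$ vary by bounded factors on balls of radius $c\rho$. Moreover,
\begin{equation} \label{eq:rho}
\rho\gtrsim\rho_0,\qquad w\lesssim\delta^{-2\eta},\qquad \int_T\rho^{-2}\,d\mathrm v=\int_T\frac{dx}{d\,(d+\delta/\ell)}\lesssim\ell .
\end{equation}

At a point $p$, let $|h|_{j,p}$ be the scale-invariant $C^{j,1/2}$ norm of the pullback of $h$ by $\exp_p$ to the ball of radius $c\rho(p)$. The pulled-back metrics have uniformly bounded geometry at this scale, so Schauder estimates hold uniformly despite the collapsing. Define
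\[
\norm h=\sup_p w^{-1}|h|_{2,p},\qquad \norm F_*=\sup_p w^{-1}\rho^2|F|_{0,p}.
\]

In the shrinking case the drift is unbounded, and we modify these norms. We take the suprema only over $|z|\le6$. Regard the $y$-components of $h$ and $F$ as functions of $z$, and put
\[
\hat h(z,t)=h(z/\sqrt{-t}),\qquad \hat F(z,t)=(-t)^{-1}\epsilon^{-2}F(z/\sqrt{-t}).
\]
To $\norm h$ and $\norm F_*$ we add $\epsilon^{-3/2}$ times the parabolic $C^{2,1/2}$ norm of $\hat h$ and the parabolic $C^{0,1/2}$ norm of $\hat F$, respectively, on $\{4\le|z|\le5\}\times[-1,0)$. Where $|z|\ge2\sqrt{-t}$, the equation $\mathbb Lh=F$ becomes $(\Delta-\partial_t)\hat h=\hat F$. By self-similarity, the interior Schauder estimates for the heat equation then give Schauder estimates for $\mathbb L$ in these norms.

\begin{lemma} \label{lem:error}
We have $\norm{E(0)}_*\lesssim\delta^{2/3}$. If $\norm{h},\norm{h'}\le\delta^{1/2}$, then
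\[
\norm{\mathcal Q(h)-\mathcal Q(h')}_*\lesssim\delta^{-2\eta}\big(\norm h+\norm{h'}\big)\norm{h-h'}.
\]
\end{lemma}

\begin{proof}
All bounds below hold with scale-invariant derivatives. For $\delta^{2/3}\le s\le1/2$, the metric $g_0$ differs by $\O(s^2)$ from the Ricci-flat metric \eqref{eq:model}, and by $\O(\delta/s)$ from the Ricci-flat metric $g_b$. Hence
\[
\rho^2|{\Ric_{g_0}}|\lesssim\min\{s^2,\delta/s\}\le\delta^{2/3}.
\]
Elsewhere in $\{r\le10\}$, $g_0$ is Ricci-flat. All other contributions to $E(0)$ on $\{r\le20\}$ are $\O(\epsilon^2)$.

For $20\le r\le1/\epsilon$, we have $g_0=g_\epsilon+t$ with $t=\O(r^{-4})$. By \eqref{eq:taylor},
\[
\Ric_{g_\epsilon+t}-\Ric_{g_\epsilon}=\Ric_{g_e+t}+\O(\epsilon^2r^{-4}).
\]
The tensor $\Ric_{g_e+t}$ vanishes for $\epsilon r\le1/2$ and is $\O(r^{-6})$ otherwise. Also $\L_{X_0}t$ and $\lambda t$ are $\O(\epsilon^2r^{-4})$. Thus $E(0)=\O(\epsilon^2r^{-4})$, which contributes $\O(\delta)$ to the norm. For $r\ge1/\epsilon$, $E(0)=0$.

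The last claim follows from the product rule in H\"older spaces and the bound $w\lesssim\delta^{-2\eta}$. Note that $\mathcal Q$ does not involve $X_0$.
\end{proof}

\section{A linear estimate} \label{sec:linear}

The only deformation of the nut positions compatible with $G$ is a change in the radius of the ring. We represent it by a tensor supported near the nuts:
\[
\Theta=\delta\sum_j\chi\Big(\frac{\ell|x-p_j|}\delta\Big)\nabla^2\inner{x}{p_j}.
\]
This tensor is $G$-invariant and $\tau$-invariant, and $|\nabla^i\Theta|\lesssim\rho_0^{-i}$. Under the rescaling \eqref{eq:nut}, it converges to $\chi(|x'|)\nabla^2x_1'$.

\begin{proposition} \label{prop:linear}
Let $k$ be large. For every $G$-invariant $F$ with $\norm F_*<\infty$, there is a unique pair of a $G$-invariant $h$ with $\norm h<\infty$ and a number $\mu$ such that
\begin{equation} \label{eq:linear}
\mathbb Lh=F+\mu\Theta,\qquad \int\inner h\Theta\,d\mathrm v=0 .
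\end{equation}
Moreover, $\norm h+\rho_0^{2+\eta}|\mu|\lesssim\delta^{-3\eta}\norm F_*$.
\end{proposition}

\begin{proof}
We first prove the estimate. Pairing \eqref{eq:linear} with $\Theta$ and integrating by parts bounds $\mu$. Together with Schauder estimates, this gives
\[
\norm h+\rho_0^{2+\eta}|\mu|\lesssim\sup(|h|/w)+\norm F_* .
\]
So if the estimate fails, there is a sequence $k\to\infty$ and solutions with
\[
\sup(|h|/w)=1,\qquad \norm h+\rho_0^{2+\eta}|\mu|\lesssim1,\qquad \norm F_*=o(\delta^{3\eta}).
\]
By \eqref{eq:barriers}, Kato's inequality and the maximum principle, there is a fixed $R$ with
\[
\sup_{|z|\ge R}(|h|/w)\lesssim\sup_{|z|=R}(|h|/w)+\norm F_* .
\]
Hence $|h|\ge cw$ at some point $q_k$ outside $\{|z|>R\}$. Rescale the metric by $\rho(q_k)^{-2}$, and normalize $h$ to have norm one at $q_k$. After passing to a subsequence, and to local covers where necessary, we obtain a nonzero $C^2_{\mathrm{loc}}$ limit $h_\infty$. We derive a contradiction for each possible location of $q_k$.

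\smallskip
\textbf{Case 1: $r\asymp1/\epsilon$.} The limit vanishes by Lemma \ref{lem:outer}. In the shrinking case, $G$ lifts to the subgroup of $U(2)$ generated by the scalars and a binary dihedral group of order $4k$. So $h_\infty$ is invariant under $U(1)\cdot\operatorname{Pin}(2)$, which acts irreducibly on $\R^4$.

\smallskip
\textbf{Case 2: $1\ll r\ll1/\epsilon$.} The limit is harmonic on $\R^4\setminus\{0\}$ and bounded by $C|y|^{-3/2}$. The singularity is removable, so $h_\infty=0$.

\smallskip
\textbf{Case 3: $s\lesssim\delta$.} The limit satisfies the hypotheses of Lemma \ref{lem:ALF} on $Y_m$. If $m=-4$, it vanishes. If $m=1$, it is $\nabla^2\inner cx$, where $c$ is fixed by all rotations about the $x_3$-axis and by the half-turn about the $x_1$-axis. So $c=0$.

\smallskip
\textbf{Case 4: $\delta\ll s\ll1$.} Use the orthonormal coframe $(U^{1/2}dx_a,U^{-1/2}\theta)$ of $g_1$. Relative to the scale $\rho$, its connection coefficients, the fiber length, and $g_0-g_1$ all tend to zero. So the components of $h$ converge to harmonic functions on $\R^3\setminus\{0\}$ bounded by $C|x|^{-\eta}$. These vanish.

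\smallskip
\textbf{Case 5: $d\lesssim\delta/\ell$.} By symmetry we may assume that the nearest nut is $p_0$. On $Y_1$, the limit satisfies $|h_\infty|=\O(s^{-\eta})$ and $Lh_\infty=\mu_\infty\chi(s)\nabla^2x_1$. Pair this equation with $\nabla^2x_1=\O(s^{-2})$. The boundary terms tend to zero, so $\mu_\infty=0$. By Lemma \ref{lem:ALF} and invariance under the half-turn about the $x_1$-axis, $h_\infty$ is a multiple of $\nabla^2x_1$. All nuts contribute equally to the integral in \eqref{eq:linear}, so this multiple is zero.

\smallskip
\textbf{Case 6: $\delta/\ell\ll d\ll1$.} By \eqref{eq:W}, $d^i|\nabla_0^iW|/W\to0$ for $i\ge1$. The ratio of the fiber length to $\rho$ is comparable to $\delta/(dW)$, which also tends to zero. As in Case 4, the components of $h$ converge to harmonic functions on $\R^3\setminus\Sigma$ bounded by $C\dist(\cdot,\Sigma)^{-\eta}$. Here $\Sigma$ is a point, an arithmetic progression of points on a line, or a line, according as $d/\delta$ tends to zero, a positive number, or infinity.

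In the first two situations, the singularities are removable. The functions are then bounded, hence constant, hence zero. In the third, invariance under rotation by $2\pi/k$ makes them invariant under translations along $\Sigma$. They are then harmonic on $\R^2\setminus\{0\}$ and bounded by $C|x|^{-\eta}$, so they vanish by Fourier expansion.

\smallskip
\textbf{Case 7: $q_k$ stays over a compact subset of $\R^3\setminus(\mathcal C\cup\{0\})$.} No rescaling is needed here. The components of $h$ converge to functions on $\R^3\setminus(\mathcal C\cup\{0\})$. We first show that the limit satisfies first-order equations. This is where the factor $\delta^{3\eta}$ is used.

Fix a small $a>0$ and let $\psi=(1-\chi(s/a))\chi(ar)$, which equals $1$ on $T$. Let $L_b$ be the operator $L$ of $g_b$. On the support of $\psi$,
\[
|L_bh-\mu\Theta|\lesssim\norm F_*\,w\rho^{-2}+C_a\delta w .
\]
By \eqref{eq:rho}, $\int_Tw^2\rho^{-2}d\mathrm v\lesssim\rho_0^{-2\eta}\ell\lesssim\delta^{-3\eta}$. Since $h$ is orthogonal to $\Theta$, it follows that $\int\psi^2\inner{L_bh}h\,d\mathrm v\to0$. Therefore
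\[
-\int\inner{L_b(\psi h)}{\psi h}\,d\mathrm v=\int|\nabla\psi|^2|h|^2\,d\mathrm v+o(1)\lesssim a^{1-2\eta}+a+o(1).
\]
Apply \eqref{eq:energy}, and let $k\to\infty$ and then $a\to0$. We find that $\tr h_\infty$ is constant, hence zero by its decay. By \eqref{eq:closed}, each of the three remaining components of $h_\infty$ is given by a $1$-form $v$ with
\[
dv=0,\qquad \div_0(V_\infty^2v)=0 .
\]
The weight gives $|v|\lesssim\dist(\cdot,\mathcal C\cup\{0\})^{-\eta}$ on bounded sets, and $|v|\lesssim s^{-3/4}$ at infinity.

The period of $v$ around $\mathcal C$ vanishes, as one sees by shrinking the loop. So $v=d\Phi$, where $\Phi$ is bounded on bounded sets and $\Phi=\O(s^{1/4})$ at infinity. Now integrate $\div_0(\Phi V_\infty^2v)=V_\infty^2|v|^2$. The function $V_\infty$ grows logarithmically at $\mathcal C$, so the boundary terms at $\mathcal C$ and at $0$ tend to zero. Since $V_\infty=\O(1/s)$, the boundary term at infinity is $\O(s^{-1/2})$. Hence $v=0$, and $h_\infty=0$.

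\smallskip
This proves the estimate, and with it uniqueness. For existence, fix $k$ and extend $b$ from \eqref{eq:barriers} to a positive function on $M$. Drop the rank one term from $\mathbb L$, and subtract a sufficiently large compactly supported invariant potential. Then $b$ is a global barrier for the resulting operator. Solving Dirichlet problems on an exhaustion and applying Schauder estimates shows that this operator is an isomorphism between our spaces. It differs from $\mathbb L$ by a compact operator. So $\mathbb L$ is Fredholm of index zero on $G$-invariant tensors, and so is the system \eqref{eq:linear}. Existence now follows from uniqueness.
\end{proof}

\begin{corollary} \label{cor:solution}
For large $k$ and each admissible $\epsilon$, there are a smooth $G$-invariant tensor $h$ and a number $\mu=\mu(\epsilon)$ with
\begin{equation} \label{eq:reduced}
E(h)=\mu\Theta,\qquad \norm h\lesssim\delta^{2/3-3\eta}.
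\end{equation}
For fixed $k$, the function $\mu(\epsilon)$ is continuous.
\end{corollary}

\begin{proof}
Send $h$ to the solution of \eqref{eq:linear} with $F=2E(0)+2\mathcal Q(h)$. By Lemma \ref{lem:error} and Proposition \ref{prop:linear}, this is a contraction of the ball $\norm h\le\delta^{1/2}$. Its fixed point satisfies \eqref{eq:reduced}, and is smooth by elliptic regularity.

If $\epsilon_i\to\epsilon$, then a subsequence of the corresponding pairs $(h_i,\mu_i)$ converges locally in $C^2$. The limit is a solution for $\epsilon$ which is orthogonal to $\Theta$ and has norm $\O(\delta^{2/3-3\eta})$. By uniqueness it is the fixed point, so $\mu$ is continuous.
\end{proof}

\section{The balancing condition} \label{sec:balance}

We compute $\mu$ by pairing \eqref{eq:reduced} with an infinitesimal dilation of the ring. The computation takes place on
\[
\Omega=\{s\ge\delta^{1/2},\ r\le\delta^{-1/8}\}\subset P,
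\]
with respect to $g_b$ unless stated otherwise. Put $A=\delta^{2/3-5\eta}$. By \eqref{eq:rho} and \eqref{eq:reduced},
\begin{equation} \label{eq:A}
|h|+\rho|\nabla h|+\rho^2|\nabla^2h|\lesssim A\min\{1,\rho^{-3/2}\}\quad\text{on }\Omega,\qquad\text{and}\qquad \ell A^2=o(\delta).
\end{equation}

\subsection{The dilation tensor}

Define
\[
u=2\delta\sum_j|x-p_j|-2m\delta s,\qquad \kappa=g_b-\tfrac12\nabla^2u .
\]
The function $u$ is smooth at the nuts, and $\Delta u=W^{-1}\Delta_0u=8$. Since $g_b$ is Ricci-flat,
\begin{equation} \label{eq:TT}
\tr\kappa=0,\qquad \div\kappa=0,\qquad L_b\kappa=0 .
\end{equation}
Let $e_0$ be the unit vector along the circle fibers. Boundary integrals $\oint$ use the area measure normalized in the same way as $d\mathrm v$.

\begin{lemma} \label{lem:kappa}
The tensor $\kappa$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item On $T$, $|\nabla u|+\rho|\nabla^2u|\lesssim1$. Also $\int\inner\Theta\kappa\,d\mathrm v=-(c_0+o(1))\,\delta\ell^{-2}$ for a constant $c_0>0$.
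\item On $\{\delta^{1/2}\le s\le1/2\}$, $|\kappa|\lesssim1$. On $\{s=\delta^{1/2}\}$, $\kappa(e_0,e_0)=1+o(1)$ and $s|\nabla\kappa|=o(1)$.
\item For $r\ge5$, $\kappa=\O(r^{-4})$ and $\nabla_{\partial_r}\kappa=-\frac4r\kappa+\O(r^{-7})$. On $\{r=\delta^{-1/8}\}$,
\[
\oint r\,\kappa(\partial_r,\partial_r)=-4\pi+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $|\nabla u|^2=W^{-1}|\nabla_0u|^2\lesssim1$ near $T$. The Hessian bound follows from Schauder estimates for $\Delta u=8$.

Near $p_0$, write $u=2\delta|x-p_0|+\tilde u$. Then
\[
\nabla_0\tilde u(p_0)=\Big(2\delta\sum_j\sin(\pi j\delta)-2m\delta\Big)p_0=\Big(\frac4\pi+o(1)\Big)p_0,
\]
and $|\nabla_0^2\tilde u|\lesssim\ell$ for $|x-p_0|\le\delta$. In the coordinates \eqref{eq:nut}, $u$ therefore equals a constant plus $(\frac4\pi+o(1))x_1$, up to a function which is $\O(\rho_0^2)$ with all derivatives on compact subsets of $Y_1$. So the rescaled tensor $\delta\kappa$ converges to $-\frac2\pi\nabla^2x_1'$. Each of the $k$ nuts contributes
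\[
-\Big(\frac2\pi+o(1)\Big)\frac1\delta\cdot\frac{\rho_0^4}{2\pi\delta}\int_{Y_1}\chi(s)|\nabla^2x_1|^2
\]
to the integral, and $k\rho_0^4\delta^{-2}=\delta\ell^{-2}$.

(b) The function $u+2m\delta s$ is uniformly smooth near the origin and has a critical point there. So $\nabla_0u=\O(s)$ for $\delta^{1/2}\le s\le1/2$. In this region, the connection coefficients of the Gibbons--Hawking frame are $\O(|\nabla_0W|)=\O(1)$. Hence $\nabla^2u$ is the pullback of $\nabla_0^2u$ up to $\O(s)$, with scale-invariant derivatives. Since $\nabla_0^2(\delta s)=\O(\delta/s)$, the claims follow.

(c) The multipole expansions have no dipole terms:
\[
u=2Qs+u_1+\O(s^{-2}),\qquad W=\frac Q{2s}+W_1+\O(s^{-4}).
\]
Here $u_1$ and $W_1$ are homogeneous of degrees $-1$ and $-3$, with spherical means $2/(3s)$ and $0$. (The mean of $|x-p_j|$ over $\{|x|=s\}$ is $s+1/(3s)$.) Since $2Qs=r^2$, the tensor $\kappa$ is homogeneous of degree $-4$ in $y$ up to $\O(r^{-6})$. This gives the first two claims.

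For the last one, we may replace $Q$ by $1$ at the cost of an error $o(1)$. Let $e=|\nabla u|^2-4u$. To leading order,
\[
e=-12u_1-16s^2W_1,\qquad \nabla u=4s\,\partial_s,\qquad |\nabla u|^2=8s.
\]
Thus $e$ has degree $-1$ and mean $-8/s$. Now $\kappa(\nabla u,\nabla u)=-\frac14\inner{\nabla u}{\nabla e}$, which equals $e$ to leading order. So $\kappa(\partial_r,\partial_r)$ has mean $-s^{-2}=-4r^{-4}$ to leading order. The normalized area of the sphere is $(1+o(1))\pi r^3$.
\end{proof}

\subsection{An improved estimate near the ring}

At the nuts $\kappa$ has size $1/\delta$, and \eqref{eq:A} alone does not control the nonlinear terms well enough. We gain what is missing from the Bianchi identity.

\begin{lemma} \label{lem:Z}
Let $S=A+\delta^{-2\eta}\rho_0|\mu|$. On $\{\dist(x,\mathcal C)\le1/8\}$,
\[
|Z|+\rho|\nabla Z|+\rho|{\Ric_g}|\lesssim S .
\]
\end{lemma}

\begin{proof}
Apply $\beta_g$ to \eqref{eq:reduced}. By \eqref{eq:bianchi},
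\begin{equation} \label{eq:Z}
\Delta_gZ+\Ric_g(Z)=-2\mu\,\beta_g(\Theta).
\end{equation}
On $T$ we have $g=g_b+h$, so $|{\Ric_g}|\lesssim A\rho^{-2}$. Consequently,
\[
|\Delta_gZ|\lesssim\big(A\sup\nolimits_T|Z|+\rho_0|\mu|\big)\rho^{-2}\quad\text{on } T,\qquad |Z|\lesssim A\quad\text{on }\partial T .
\]

Consider the smooth function $B=\delta\sum_j(|x-p_j|+\delta)^{\eta-1}$ on $T$. It satisfies $|B|+\rho|\nabla B|+\rho^2|\nabla^2B|\lesssim1$. A direct computation gives
\[
-\Delta_0B\ge\eta(1-\eta)\,\delta\sum_j\frac{(|x-p_j|+\delta)^{\eta-2}}{|x-p_j|}\gtrsim\frac{\delta^\eta}{d\,(d+\delta)}.
\]
Hence $-\Delta_{g_b}B\gtrsim\delta^\eta\ell^{-1}\rho^{-2}$. By \eqref{eq:A}, it follows that $-\Delta_gB\ge\delta^{2\eta}\rho^{-2}$ for large $k$. Kato's inequality and the maximum principle now give
\[
\sup\nolimits_T|Z|\lesssim A+\delta^{-2\eta}\big(A\sup\nolimits_T|Z|+\rho_0|\mu|\big).
\]
Since $\delta^{-2\eta}A\to0$, we get $\sup_T|Z|\lesssim S$. The interior gradient estimate for \eqref{eq:Z} bounds $\nabla Z$, and then \eqref{eq:reduced} bounds $\Ric_g$.
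\end{proof}

\subsection{Computation of the obstruction}

\begin{proposition} \label{prop:balance}
Uniformly in $\epsilon$,
\[
-(c_0+o(1))\,\delta\ell^{-2}\mu=8\pi m\delta-4\pi(\Lambda-2K)\epsilon^2+o(\delta).
\]
\end{proposition}

\begin{proof}
Let $q=g-g_b$ and $N=\Ric_g-\Ric'_{g_b}(q)$. Equation \eqref{eq:reduced} reads
\[
\mu\Theta=\Ric'_{g_b}(q)-\tfrac12\L_Zg_b-\lambda g_b+\mathcal N,\qquad \mathcal N=N-\tfrac12\L_Zq-\lambda q .
\]
Pair it with $\kappa$ and integrate over $\Omega$. By \eqref{eq:bianchi} and \eqref{eq:TT},
\begin{equation} \label{eq:green}
\mu\int\inner\Theta\kappa\,d\mathrm v=I_{\mathrm{out}}-I_{\mathrm{in}}+\int_\Omega\inner{\mathcal N}\kappa\,d\mathrm v .
\end{equation}
Here $I_{\mathrm{out}}$ and $I_{\mathrm{in}}$ are the values on the two boundary components of
\[
I=\oint\Big(-\tfrac12\inner{\nabla_\nu q}\kappa+\tfrac12\inner q{\nabla_\nu\kappa}+\kappa\big(\beta_{g_b}(q)-Z,\nu\big)\Big),
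\]
where the unit normal $\nu$ points towards increasing $s$.

\smallskip
\textbf{Step 1: the inner boundary.} On $\{s=\delta^{1/2}\}$ we have $q=g_1-g_b+h$ and $Z=\beta_{g_0}(h)$. The area is $\O(s^2)$, so $h$ and $Z$ contribute $\O(As)=o(\delta)$. Up to a relative error $o(1)$, which also holds for the first derivatives,
\[
g_1-g_b=\varphi\,\big(g_b-2e_0\otimes e_0\big),\qquad \varphi=\frac{2m\delta}s .
\]
The right side has trace $2\varphi$, and divergence $\nabla\varphi$ to leading order. So $\beta_{g_b}$ annihilates it to leading order. By Lemma \ref{lem:kappa}(b), $\inner{g_b-2e_0\otimes e_0}\kappa=-2+o(1)$, and the term containing $\nabla\kappa$ contributes $o(\delta)$. The normalized flux of a function of $x$ equals its Euclidean flux. Therefore
\[
I_{\mathrm{in}}=\oint\partial_\nu\varphi+o(\delta)=-8\pi m\delta+o(\delta).
\]

\smallskip
\textbf{Step 2: the outer boundary.} On $\{r=\delta^{-1/8}\}$ we have $q=g_\epsilon-g_e+h$ and $Z=X_\epsilon+\beta_{g_0}(h)$. The terms containing $h$ contribute $\O(Ar^{-7/2})=o(\delta)$. By \eqref{eq:taylor} and \eqref{eq:ALE}, up to a further error $o(\delta)$ we may compute in the flat metric with $q=\epsilon^2H(y)$ and $Z=\epsilon^2(3K-\Lambda)y$.

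Write $\kappa_{rr}=\kappa(\partial_r,\partial_r)$. Since $\kappa$ is trace-free, $\inner H\kappa=\frac K3r^2\kappa_{rr}$. The tensors $H$ and $\kappa$ have degrees $2$ and $-4$, so the first two terms of the integrand add up to $-\epsilon^2Kr\kappa_{rr}$. Also $\div H=Ky$ and $\tr H=-Kr^2$, so $\beta(H)=2Ky$. By Lemma \ref{lem:kappa}(c),
\[
I_{\mathrm{out}}=\epsilon^2\big(-K+2K-(3K-\Lambda)\big)\oint r\kappa_{rr}+o(\delta)=-4\pi(\Lambda-2K)\epsilon^2+o(\delta).
\]

\smallskip
\textbf{Step 3: the remainder away from the ring.} Let $\psi=\chi(16\dist(x,\mathcal C))$. On the support of $1-\psi$, we have $|\kappa|\lesssim(1+r)^{-4}$, and
\[
|\mathcal N|\lesssim\begin{cases}
(\delta/s+A)^2s^{-2} & \text{for } r\le10,\\
(\delta r^2+A)^2r^{-2} & \text{for } r\ge10.
\end{cases}
\]
Hence $\int_\Omega(1-\psi)|\inner{\mathcal N}\kappa|\,d\mathrm v\lesssim\delta^{3/2}+\delta^{7/4}+A^2=o(\delta)$.

\smallskip
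\textbf{Step 4: the remainder near the ring.} Here $q=h$. We claim that
\begin{equation} \label{eq:claim}
\Big|\int\psi\inner{\mathcal N}\kappa\,d\mathrm v\Big|\lesssim\ell AS .
\end{equation}
By Lemma \ref{lem:Z}, $|\L_Zh|+|\lambda h|\lesssim AS/\rho$. Since $|\kappa|\lesssim1/\rho$, these terms satisfy \eqref{eq:claim} by \eqref{eq:rho}.

For the remaining term, we have $|N|\lesssim A^2\rho^{-2}$, so $\int_T|N|\,d\mathrm v\lesssim\ell A^2$. Write $\inner N\kappa=\tr N-\frac12\inner N{\nabla^2u}$ and $\div N=\beta_{g_b}(N)+\frac12\nabla\tr N$. Integrating by parts twice, and using $\Delta u=8$ and $|\nabla u|\lesssim1$, we get
\[
\int\psi\inner N\kappa\,d\mathrm v=\frac12\int\psi\inner{\beta_{g_b}(N)}{\nabla u}\,d\mathrm v+\O(\ell A^2).
\]
The Bianchi identity for $g$ and its linearization at the Ricci-flat metric $g_b$ give
\[
\beta_{g_b}(N)=(\beta_{g_b}-\beta_g)(\Ric_g)=(g_b^{-1}-g^{-1})\star\nabla\Ric_g+\nabla h\star\Ric_g,
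\]
where $\star$ denotes contractions using $g_b$ and $g$. Integrate by parts once more to remove the derivative from $\Ric_g$. By Lemma \ref{lem:kappa}(a) and Lemma \ref{lem:Z}, the resulting integrand is $\O(A\rho^{-1}|{\Ric_g}|)=\O(AS\rho^{-2})$. This proves \eqref{eq:claim}.

Finally,
\[
\ell AS\lesssim\ell A^2+\ell A\delta^{1-2\eta}|\mu|=o(\delta)+o(\delta\ell^{-2})|\mu| .
\]
Substituting the four steps and Lemma \ref{lem:kappa}(a) into \eqref{eq:green} proves the proposition.
\end{proof}

\begin{corollary} \label{cor:soliton}
For every large $k$, even in the steady case, there is an admissible $\epsilon$ for which the complete metric $g=g_0+h$ satisfies
\[
\Ric_g=\tfrac12\L_Zg+\lambda g .
\]
\end{corollary}

\begin{proof}
At $\epsilon^2=\frac12c_*\delta$, the right side in Proposition \ref{prop:balance} is $4\pi m\delta+o(\delta)$. At $\epsilon^2=2c_*\delta$, it is $-8\pi m\delta+o(\delta)$. So the continuous function $\mu(\epsilon)$ changes sign.
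\end{proof}

\section{Proofs of the main theorems} \label{sec:proofs}

Fix $k$ and $\epsilon$ as in Corollary \ref{cor:soliton}. Constants may now depend on $k$. Before rescaling, we record one fact about the curvature. We have $|{\Rm_g}|\le C\rho^{-2}$ everywhere, and $|{\Rm_g}|\ge c\rho_0^{-2}$ at the nuts by \eqref{eq:nut}, with $c$ and $C$ independent of $k$. So for large $k$,
\begin{equation} \label{eq:components}
\text{distinct nuts of $M$ lie in distinct components of } \{|{\Rm_g}|\ge c\rho_0^{-2}\}.
\end{equation}
From now on, replace $(g,Z)$ by $(\epsilon^2g,\epsilon^{-2}Z)$, so that $\Ric=\frac12\L_Zg+\Lambda g$.

\subsection{The steady case}

On the end, $g-g_B$ and $Z-\nabla f_B$ are $\O(e^{-2f_B/3})$. Schauder estimates for the equation $E(h)=0$ give the same bound for all their derivatives.

\begin{lemma} \label{lem:gradient}
There is a function $f$ on $M$ with $\Ric=\nabla^2f$, such that $f-f_B=\O(e^{-2f_B/3})$ with all derivatives.
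\end{lemma}

\begin{proof}
The scalar curvature satisfies $\Delta R+\inner Z{\nabla R}=-2|{\Ric}|^2$ and tends to zero at infinity. So $R\ge0$.

Extend $f_B$ smoothly to $M$. On the Bryant soliton, $4\Delta-R-1$ annihilates $e^{f_B/2}$. Hence on $M$,
\[
(4\Delta-R-1)e^{f_B/2}=\O(e^{-f_B/6}).
\]
This operator has a negative zeroth order term, and it sends $e^{-f_B/6}$ to at most $-\frac12e^{-f_B/6}$ near infinity. By exhaustion, there is a solution $v=e^{f_B/2}+\O(e^{-f_B/6})$ of $4\Delta v=(R+1)v$. It is positive by the maximum principle. The function $f=2\log v$ has the stated asymptotics and satisfies $2\Delta f+|\nabla f|^2-R=1$.

Let $\mathcal T=\Ric-\nabla^2f=\frac12\L_{Z-\nabla f}\,g$. The Bianchi identity gives
\[
\div(e^f\mathcal T)=\tfrac12e^f\,\nabla\big(R-2\Delta f-|\nabla f|^2\big)=0 .
\]
Therefore $|\mathcal T|^2e^f=\div\big(e^f\mathcal T(Z-\nabla f)\big)$. The vector field on the right is $\O(e^{-f_B/3})$, and the areas of the level sets of $f_B$ grow polynomially. Integrating gives $\mathcal T=0$.
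\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steady}]
Take $k=2n-4$, so that $\Gamma=\tilde D_n$. Lemma \ref{lem:gradient} gives the estimates in (a). The quotient of the Bryant soliton is noncollapsed and asymptotically cylindrical, and these properties are unaffected by exponentially small errors on the end.

For (c), the attached piece of $Y_{-4}$ has Euler characteristic $1$. The rest of $M$ is a free $\Z_2$-quotient of a manifold with a circle action having $k$ isolated fixed points. Hence the Euler characteristic is $1+k/2=n-1$.

For (b), let $\mathcal I$ be the isometry group. On the end, $\Ric_{g_B}\ge cf_B^{-2}g_B$, so $g$ has positive Ricci curvature there and has no nonzero parallel vector field. If $\gamma\in\mathcal I$, then $f\circ\gamma-f$ has vanishing Hessian, so it is constant. The constant is zero because $f$ attains its minimum. Thus $\mathcal I$ preserves the proper function $f$, and is a compact Lie group.

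We now pass to the link, as in \cite[\S3.3]{Law}. By (a), the flow lines of $\nabla f$ that go to infinity are parametrized by their limiting directions in $SU(2)/\tilde D_n$. The rescaled metrics on the level sets converge to the round metric. Since $\mathcal I$ commutes with the flow, we obtain a homomorphism from $\mathcal I$ to the isometry group of the link. It is injective, because an element of its kernel is the identity on the end. The Killing fields of the link are generated by left multiplications \cite[\S6.3]{Law}. So the Lie algebra $\mathfrak i$ of $\mathcal I$ is a subalgebra of $\mathfrak{su}(2)$.

Let $\gamma\in G\subset\mathcal I$ cover the rotation by $2\pi/k$ about the $x_3$-axis. On the end, the two lifts of this rotation that commute with $\tau$ differ by a half-turn of the fibers. So $\gamma^2$ acts on the link as left multiplication by an element of the circle $\mathbb T\subset SU(2)$ covering the rotations about this axis. Its adjoint action on $\mathfrak{su}(2)$ is rotation by $4\pi/k$, and it preserves $\mathfrak i$.

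Suppose $\mathfrak i\ne0$. Then $\mathfrak i$ is a line or all of $\mathfrak{su}(2)$, so it contains the Lie algebra of $\mathbb T$. By injectivity, $\gamma^2$ lies in the identity component of $\mathcal I$. It therefore preserves each component of the set in \eqref{eq:components}. But $\gamma^2$ moves $p_0$ to $p_2$, which is a different nut of $M$. This contradiction shows that $\mathcal I$ is finite.
\end{proof}

\subsection{The shrinking case}

\begin{proof}[Proof of Theorem \ref{thm:shrinker}]
Take $k=n+1$, so that $\Gamma=\Z_n$. The circle action on $M$ has $k+1$ isolated fixed points, so the Euler characteristic is $n+2$.

Since $\norm h$ is finite, we have $|{\Rm_g}|=\O(|z|^{-2})$ and $Z=-z/2+\O(|z|^{-1})$ on the end. Thus $(M,g,Z)$ is a complete shrinking Ricci soliton with bounded curvature and complete vector field. Naber \cite[Theorem 1.2]{Naber} proved that every such metric is a shrinking GRS for some potential. Munteanu--Wang \cite{MW} proved that a shrinking GRS whose Ricci curvature tends to zero at infinity is asymptotically conical.

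If $g$ were K\"ahler, it would be a shrinking gradient K\"ahler--Ricci soliton surface whose scalar curvature tends to zero. By Conlon--Deruelle--Sun \cite[Theorem E]{CDS}, the only such solitons are flat $\C^2$ and the Feldman--Ilmanen--Knopf soliton on the blowup of $\C^2$ at a point. Their Euler characteristics are $1$ and $2$, so $g$ is not K\"ahler.
\end{proof}

\end{document}
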